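\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\pt}{\partial}
\newcommand{\lo}{\mathcal{L}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\cc}{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}

\title[Hypoelliptic diffusions with measurable coefficients]
{Krylov--Safonov estimates for a model class of hypoelliptic diffusions with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider Kolmogorov operators in non-divergence form whose drift is linear and satisfies the Kalman rank condition, and whose diffusion coefficient is measurable and uniformly elliptic in the directions of the noise. We prove Krylov's $L^p$ estimate, a H\"older estimate and the Harnack inequality, for an arbitrary ellipticity ratio. This includes the kinetic Fokker--Planck equation. The proof conditions the diffusion on a noisy observation of its position, where the covariance of the noise is an average of controllability Gramians. A stationary version of the argument shows that, in every dimension, the total variation distance to the standard Gaussian law is at most eight times the Stein discrepancy.
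\end{abstract}
\maketitle

\section{Introduction}
A uniformly elliptic diffusion spreads out however rough its coefficients are. Krylov~\cite{krylov} showed that its occupation measure has a density with some extra integrability, and Krylov and Safonov~\cite{KS} deduced H\"older estimates and the Harnack inequality. These results rest on the convex geometry behind the maximum principle of Aleksandrov, Bakelman and Pucci. That geometry is of little help when the noise reaches some coordinates only through the drift.

For Kolmogorov operators with constant coefficients, the Harnack inequality is proved by Lanconelli and Polidoro~\cite{LP}. For measurable coefficients in divergence form, H\"older estimates and, in the kinetic case, the Harnack inequality are obtained in~\cite{WZ,GIMV}. In non-divergence form, the earlier results require more of the coefficients: H\"older continuity in~\cite{DFP}, vanishing mean oscillation in~\cite{BCM} and continuity in~\cite{menozzi}. The closest work is by Abedin and Tralli~\cite{AT}, whose Harnack inequality needs either continuity or an ellipticity ratio close to one. Whether the Krylov--Safonov theorem holds without such a restriction, already for the kinetic equation, is one of the open problems collected by Silvestre~\cite{silvestre}. We answer it affirmatively for every linear drift satisfying the Kalman condition.

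Our starting point is Habermann's analysis~\cite{habermann} of the bridges of the constant coefficient diffusions in this class. There, conditioning on the endpoint is expressed through the controllability Gramian, and an anisotropic rescaling makes the Gramian non-degenerate in small time. With rough coefficients the process is no longer Gaussian. We put the Gaussian structure into the observation instead, and condition on the endpoint plus a noise built from the Gramian.

Throughout, $A$ is a $d\times d$ matrix and $B$ is a $d\times m$ matrix. Let $E_k$ be the span of the columns of $B,AB,\dots,A^{k-1}B$, and set $d_k=\dim E_k$ and $d_0=0$. We assume the Kalman condition
\begin{equation}\label{kalman}
E_n=\R^d\quad\text{for some }n,
\end{equation}
take $n$ minimal, and put $Q=\sum_{k=1}^n(2k-1)(d_k-d_{k-1})$. For $0<\lambda\le\Lambda$, let $\cs$ be the set of symmetric $m\times m$ matrices with spectrum in $[\lambda,\Lambda]$. We study
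\begin{equation}\label{operator}
\lo=\pt_t+\langle Ax,\nabla\rangle+\tfrac12\tr\left(Ba(t,x)B^*\nabla^2\right),
\end{equation}
where $a\colon\R^{1+d}\to\cs$ is measurable. We call a process $X$ \emph{admissible}, started at $(t_0,x_0)$, if
\[
X_t=x_0+\int_{t_0}^tAX_s\dd s+BM_t\qquad(t\ge t_0),
\]
where $M$ is a continuous martingale in $\R^m$ with $M_{t_0}=0$ and $\mathrm{d}\langle M\rangle_t=a_t\dd t$ for a progressively measurable $\cs$-valued process $(a_t)$. No Markov property is required. With the constant $\kappa=\kappa(A,B)$ defined in~\eqref{kappa}, set
\[
p_0=Q+2+8\kappa m^2(\Lambda/\lambda)^2 .
\]

\begin{thm}\label{krylovthm}
Let $p\in[p_0,\infty)$ and $T>0$. There is a constant $C$, depending only on $A,B,\lambda,\Lambda,p$ and $T$, such that every admissible process started at time $0$ satisfies
\[
\E\int_0^Tf(t,X_t)\dd t\le C\|f\|_{L^p([0,T]\times\R^d)}
\]
for all Borel functions $f\ge0$.
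\end{thm}

We make no claim that $p_0$ is optimal. In particular, we leave open whether the exponent can be taken independent of $\Lambda/\lambda$, as it can in the elliptic case. Write $\ball_r$ for the open ball of radius $r$ about $0$ in $\R^d$, and set
\[
\cd=[0,7]\times\overline\ball_R,\qquad
\cd^-=[0,1]\times\overline\ball_1,\qquad
\cd^+=[4,5]\times\overline\ball_1 .
\]

\begin{thm}\label{harnack}
Let $p\in[p_0,\infty)$. There are $R\ge4$, $\alpha>0$ and $C$, depending only on $A,B,\lambda,\Lambda$ and $p$, with the following property. If $u$ is $C^2$ in a neighbourhood of $\cd$ and $f=\lo u$, then
\begin{equation}\label{holder}
\|u\|_{C^\alpha(\cd^-)}\le C\Big(\sup_{\cd}|u|+\|f\|_{L^p(\cd)}\Big).
\end{equation}
If moreover $u\ge0$ on $\cd$, then
\begin{equation}\label{harnackineq}
\sup_{\cd^+}u\le C\Big(\inf_{\cd^-}u+\|f\|_{L^p(\cd)}\Big).
\end{equation}
\end{thm}

These are a priori estimates: the constants do not depend on the smoothness of $u$ or of $a$. They hold with the same constants after the changes of coordinates~\eqref{theta}, and hence on small cylinders around every point.

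The mechanism behind Theorem~\ref{krylovthm} is the following. As the observation noise decreases, the conditional mean of $a_t$ is a bounded martingale, so its total quadratic variation is bounded. The Fokker--Planck equation shows that the smoothed law can only concentrate by using up some of this quadratic variation. The Gramian makes this true in all $d$ directions.

The same mechanism applies to Stein kernels, which arise in a first order form of the stationary equation with drift $-x$. Let $X$ be a square integrable random vector in $\R^d$. A square integrable random matrix $\tau$, defined on the same probability space, is a \emph{Stein kernel} for $X$ if
\begin{equation}\label{steinid}
\E[X_j\varphi(X)]=\sum_{i=1}^d\E[\tau_{ji}\,\pt_i\varphi(X)]
\quad\text{for all $j$ and all }\varphi\in C_c^\infty(\R^d).
\end{equation}
Its \emph{discrepancy} is $S=(\E|\tau-I|^2)^{1/2}$. Here and below, $|\cdot|$ is the Hilbert--Schmidt norm on matrices. Let $\gamma$ be the standard Gaussian measure on $\R^d$.

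\begin{thm}\label{stein}
In every dimension, if $X$ has a Stein kernel with discrepancy $S$, then
\[
d_{\rm TV}(X,\gamma):=\sup_{E\text{ Borel}}|\pr(X\in E)-\gamma(E)|\le8S .
\]
\end{thm}

For $d=1$ such a bound is the basic estimate of Stein's method~\cite{NP}. For $d\ge2$ the usual proof fails, because solutions of Stein's equation with bounded data can have unbounded Hessian. The known substitutes bound the Wasserstein distance~\cite{LNP}, bound the distance over convex sets with a constant that grows with $d$~\cite{NPY}, or require further information such as finite Fisher information~\cite{LNP} or membership of a Wiener chaos~\cite{NPS,HMP}. Our account of earlier work on both problems reflects the literature known to us, and we have not been able to compare with the most recent preprints.

Several ingredients are borrowed. That a nearly constant coefficient rules out concentration is the principle of De Philippis and Rindler~\cite{DPR}. Square function conditions for absolute continuity appear in~\cite{FKP}, and the combination of heat flow with a Bellman function in~\cite{PV}. Testing a Fokker--Planck equation against a function of the density is standard~\cite{BKRS}, and correlating the coordinates to gain the missing directions is the idea of hypocoercivity~\cite{villani}. Our covering argument is that of~\cite{KS}, whose kinetic version is in~\cite{IS}. Conditional Stein kernels along the Ornstein--Uhlenbeck flow are used in~\cite{NPS,LNP}.

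Section~\ref{sec:smooth} constructs the smoothing, and Section~\ref{sec:scale} proves Theorem~\ref{krylovthm}. Theorem~\ref{harnack} is derived in Section~\ref{sec:hit}. Section~\ref{sec:stein}, which can be read independently, proves Theorem~\ref{stein}. Examples follow in Section~\ref{sec:ex}.

\section{Gaussian smoothing in the model class}\label{sec:smooth}
We first recall the rescaling used in~\cite{LP,habermann}. Choose an orthonormal basis of $\R^d$ whose first $d_k$ vectors span $E_k$, for each $k$, and split vectors into $n$ blocks accordingly. Let $D_r$ multiply the $k$th block by $r^{2k-1}$. Then $D_rB=rB$ and $\det D_r=r^Q$. Set $A_r=r^2D_r^{-1}AD_r$.

\begin{lemma}\label{rescale}
The map $r\mapsto A_r$ extends continuously to $[0,1]$, and every pair $(A_r,B)$ has the same spaces $E_k$ as $(A,B)$.
\end{lemma}
\begin{proof}
As $AE_l\subset E_{l+1}$, the block $A_{kl}$ vanishes for $k\ge l+2$. The corresponding block of $A_r$ is $r^{2(l+1-k)}A_{kl}$, which gives the extension. The blocks of $A_r^kB$ after the $(k+1)$th vanish. The $(k+1)$th block is $A_{k+1,k}\cdots A_{21}B_1$, where $B_1$ is the first block of $B$. It does not depend on $r$, and the case $r=1$ shows that it is surjective. The claim follows by induction on $k$.
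\end{proof}

By Lemma~\ref{rescale}, the integral of $\e^{-tA_r}BB^*\e^{-tA_r^*}$ against a positive continuous weight on a bounded interval is positive definite, uniformly in $r\in[0,1]$. We let $\kappa$ be the least constant such that
\begin{equation}\label{kappa}
BB^*\le\kappa\int_0^1t\,\e^{-tA_r}BB^*\e^{-tA_r^*}\dd t\qquad\text{for all }r\in[0,1].
\end{equation}
Since $(A_r)_{r'}=A_{rr'}$, \emph{all constants in Sections~\ref{sec:smooth} to~\ref{sec:hit} can be, and are, chosen to work for all matrices $A_r$ with $0<r\le1$ in place of $A$.}

For $s>0$, define the Gramian and its running average by
\[
\Gamma_s=\int_0^s\e^{-tA}BB^*\e^{-tA^*}\dd t,\qquad
\Sigma_s=\frac1s\int_0^s\Gamma_t\dd t .
\]
We write $\Sigma_s'$ for the derivative in $s$.

\begin{lemma}\label{gramian}
For $s\in(0,1]$, we have $\det\Sigma_s\ge cs^Q$ with $c>0$, and
\[
A\Sigma_s+\Sigma_sA^*=BB^*-\frac{\Gamma_s}{s},\qquad
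\frac{BB^*}{\kappa}\le\Sigma_s'\le\frac{\Gamma_s}{s}.
\]
\end{lemma}
\begin{proof}
Put $g(t)=\e^{-tA}BB^*\e^{-tA^*}$. Then
\[
\Sigma_s=\int_0^s\Big(1-\frac ts\Big)g(t)\dd t,\qquad
\Sigma_s'=\int_0^s\frac t{s^2}\,g(t)\dd t\le\frac{\Gamma_s}s .
\]
As $Ag+gA^*=-g'$, an integration by parts gives the identity. Let $r=\sqrt s$, and let $g_r$ be defined as $g$ with $A_r$ in place of $A$. We have $g(st)=s^{-1}D_rg_r(t)D_r$, and so
\[
\Sigma_s=D_r\int_0^1(1-t)g_r(t)\dd t\,D_r,\qquad
\Sigma_s'=\frac1sD_r\int_0^1t\,g_r(t)\dd t\,D_r .
\]
The first formula bounds the determinant. The second, together with~\eqref{kappa} and $D_rBB^*D_r=sBB^*$, gives the lower bound on $\Sigma_s'$.
\end{proof}

Multiplying $B$ by a positive constant and dividing $M$ by it changes neither $X$ nor $\kappa$. Until the end of Section~\ref{sec:scale}, we may therefore assume
\[
\lambda=2,\qquad\Lambda=2K,
\]
where $K$ is the ellipticity ratio. Let $X$ be admissible and started at time $0$, and let $G_s$ be the centred Gaussian density with covariance $\Sigma_s$. Define functions of $(s,t,x)$ by
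\[
\rho=\E[G_s(x-X_t)],\qquad V=\E[a_tG_s(x-X_t)],\qquad
b=\frac V\rho,\qquad w=\frac{\nabla\rho}\rho .
\]
Thus $\rho>0$ is the density of $X_t$ plus an independent Gaussian noise, and $b$ is the conditional mean of $a_t$ given that this sum equals $x$. In particular, $b$ takes values in $\cs$. Write $\pt_i^B=\sum_jB_{ji}\pt_j$.

\begin{lemma}\label{equations}
We have $\pt_s(\rho,V)=\frac12\tr(\Sigma_s'\nabla^2)(\rho,V)$. Moreover, $\rho$ is absolutely continuous in $t$, and
\begin{equation}\label{FP}
\pt_t\rho=-\dv(\rho Ax)+\frac12\sum_{i,j=1}^m\pt_i^B\pt_j^B\big((b_{ij}-\delta_{ij})\rho\big)
+\frac1{2s}\tr\left(\Gamma_s\nabla^2\rho\right).
\end{equation}
\end{lemma}
\begin{proof}
The first equation holds for $G_s$, and hence for $\rho$ and $V$. By It\^o's formula,
\[
\pt_t\rho=-\E\langle AX_t,\nabla G_s(x-X_t)\rangle+\frac12\sum_{i,j}\pt_i^B\pt_j^BV_{ij}.
\]
Write $X_t=x-y$. Since $yG_s(y)=-\Sigma_s\nabla G_s(y)$, we have
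\[
\langle Ay,\nabla G_s(y)\rangle=\dv(G_sAy)-G_s\tr A
=-\tfrac12\tr\big((A\Sigma_s+\Sigma_sA^*)\nabla^2G_s\big)-G_s\tr A .
\]
Inserting the identity from Lemma~\ref{gramian} gives~\eqref{FP}.
\end{proof}

The second order part of~\eqref{FP} is elliptic in every direction, because $b-I\ge I$ and $\Gamma_s>0$. This is the reason for our choice of $\Sigma_s$.

\section{Small-scale analysis for the smoothed law}\label{sec:scale}
Fix $p\ge p_0$ and set $\theta=1/(p-1)$, so that $q=1+\theta$ is the conjugate exponent. Put $H=4mK^2$. Then
\begin{equation}\label{choice}
|b|^2\le H,\qquad\theta\le1/Q\le1,\qquad2\theta Hm\kappa\le1 .
\end{equation}
For a vector $\xi$, write $|\xi|_s^2=\langle\Sigma_s'\xi,\xi\rangle$, and set $|\nabla b|_s^2=\sum_{i,j}|\nabla b_{ij}|_s^2$. For a function $h$, abbreviate
\[
[h]_s=\int_0^T\int_{\R^d}\e^{\theta t\tr A}\rho^q\,h\dd x\dd t .
\]

The integrations by parts below are justified by the following bounds, which are uniform for $t\le T$ and for $s$ in a compact subset of $(0,1]$. The functions $\rho$ and $b$ are bounded. The first and second spatial derivatives of $\rho$ and $V$ are integrable in $x$, and so are $|x|\rho$ and $|x||\nabla\rho|$. Finally, by the Cauchy--Schwarz inequality,
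\[
\rho\,\big(|w|^2+|\nabla b|^2\big)\le C\,\E\left[\frac{|\nabla G_s|^2}{G_s}(x-X_t)\right],
\]
which is integrable in $x$.

We obtain one inequality from the evolution in $t$ and one from the evolution in $s$.

\begin{lemma}\label{timelemma}
For $s\in(0,1]$, we have
\[
\big[|w|_s^2\big]_s\le\frac{m\kappa}4\big[|\nabla b|_s^2\big]_s+\frac2\theta\|G_s\|_q^q .
\]
\end{lemma}
\begin{proof}
Let $\beta\in\R^m$ have components $\beta_i=\sum_j\pt_j^Bb_{ij}$. Multiplying~\eqref{FP} by $q\rho^\theta$ and integrating by parts yields
\[
\frac{\mathrm d}{\mathrm dt}\int\rho^q\dd x
=-\theta\tr A\int\rho^q\dd x-\frac{q\theta}2\int\rho^q\,\mathcal E\dd x,
\]
where
\[
\mathcal E=s^{-1}\langle\Gamma_sw,w\rangle+\langle(b-I)B^*w,B^*w\rangle+\langle B^*w,\beta\rangle .
\]
Lemma~\ref{gramian} and $b-I\ge I$ give $\mathcal E\ge|w|_s^2-|\beta|^2/4$ and
\[
|\beta|^2\le m\sum_{i,j}|B^*\nabla b_{ij}|^2\le m\kappa|\nabla b|_s^2 .
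\]
Now multiply by $\e^{\theta t\tr A}$ and integrate over $[0,T]$. The term at time $T$ is non-negative, and at time $0$ the density $\rho$ is a translate of $G_s$. Hence $[\mathcal E]_s\le2(q\theta)^{-1}\|G_s\|_q^q$, which proves the lemma.
\end{proof}

\begin{lemma}\label{scalelemma}
The function $F(s)=\big[2H-|b|^2\big]_s$ satisfies
\[
-F'(s)\le4\theta H\big[|w|_s^2\big]_s-\tfrac12\big[|\nabla b|_s^2\big]_s .
\]
\end{lemma}
\begin{proof}
Consider $\Phi(\rho,V)=\rho^q(2H-|V/\rho|^2)$ as a function of the independent variables $\rho$ and $V$. Along a straight line with direction $(\dot\rho,\dot V)$, put $\omega=\dot\rho/\rho$. The derivatives of $b=V/\rho$ are $\dot b=(\dot V-b\dot\rho)/\rho$ and $\ddot b=-2\omega\dot b$. Therefore
\[
\ddot\Phi=\rho^q\Big(q\theta\,(2H-|b|^2)\,\omega^2-4\theta\omega\langle b,\dot b\rangle-2|\dot b|^2\Big).
\]
By~\eqref{choice}, we have $q\le2$ and $4\theta|\omega||b||\dot b|\le|\dot b|^2+4\theta H\omega^2$, so
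\begin{equation}\label{hessian}
\ddot\Phi\le\rho^q\big(8\theta H\omega^2-|\dot b|^2\big).
\end{equation}
Write $\Sigma_s'=\sum_k\xi_k\xi_k^*$ with vectors $\xi_k\in\R^d$. Lemma~\ref{equations} and the chain rule give
\[
\pt_s\Phi(\rho,V)=\tfrac12\tr(\Sigma_s'\nabla^2)\Phi(\rho,V)-\tfrac12\sum_k\ddot\Phi_k ,
\]
where $\ddot\Phi_k$ is taken in the direction $\pt_{\xi_k}(\rho,V)$. For this direction, $\omega=\langle w,\xi_k\rangle$ and $\dot b=\pt_{\xi_k}b$. The first term on the right integrates to zero in $x$, and~\eqref{hessian} bounds the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{krylovthm}]
Insert Lemma~\ref{timelemma} into Lemma~\ref{scalelemma}. The coefficient of $[|\nabla b|_s^2]_s$ becomes $\theta Hm\kappa-\frac12$, which is at most zero by~\eqref{choice}. Thus
\[
-F'(s)\le8H\|G_s\|_q^q\le8H\|G_s\|_\infty^\theta\le Cs^{-Q\theta/2}\le Cs^{-1/2},
\]
where we used the bound on $\det\Sigma_s$. Also $F(1)\le C$, since $\rho$ is a probability density in $x$ which, for $s=1$, is bounded by $\|G_1\|_\infty$. It follows that
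\[
H[1]_s\le F(s)\le F(1)+C\int_0^1\sigma^{-1/2}\dd\sigma\le C\qquad\text{for all }s\in(0,1].
\]
So $\rho$ is bounded in $L^q([0,T]\times\R^d)$, uniformly in $s$. As $s\to0$, we have $\Sigma_s\to0$, and $\rho\dd x\dd t$ converges weakly to the occupation measure $\pr(X_t\in\mathrm dx)\dd t$. This measure therefore has a density obeying the same $L^q$ bound, and H\"older's inequality completes the proof.
\end{proof}

\section{Hitting probabilities and the Harnack inequality}\label{sec:hit}
We return to general $\lambda$ and $\Lambda$. For $z=(t,x)$ and $r>0$, set
\begin{equation}\label{theta}
\Theta_{z,r}(s,y)=\big(t+r^2s,\ \e^{r^2sA}x+D_ry\big).
\end{equation}
Let $\cc=(-1,1)\times\ball_1$ and $\cc_r(z)=\Theta_{z,r}(\cc)$. Let $\Psi_h(t,x)=(t+h,\e^{hA}x)$ be the flow of the drift. The following facts are checked by direct substitution.
\begin{itemize}
\item The map $\Theta_{z,r}$ multiplies volumes by $r^{Q+2}$. For $z$ and $\zeta$ in bounded sets and $r\le1$, we have $|\Theta_{z,r}(\zeta)-z|\le Cr$.
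\item In the coordinates $(s,y)$, admissible processes, cylinders and flow lines for $A$ become those for $A_r$, with radii divided by $r$.
\item In these coordinates, $r^2\lo$ takes the form~\eqref{operator} with $A_r$ in place of $A$. The $L^p$ norm of the right-hand side is multiplied by $r^{2-(Q+2)/p}$, which is at most $r$ for $r\le1$.
\end{itemize}
A cylinder of radius at most $2$ which meets $\cc$ lies in a fixed bounded set. By the second fact, there is thus a constant $L$ such that, for $r\le1$,
\begin{equation}\label{engulf}
r'\le2r\ \text{ and }\ \cc_{r'}(z')\cap\cc_r(z)\neq\emptyset
\quad\Longrightarrow\quad\cc_{r'}(z')\subset\cc_{Lr}(z).
\end{equation}
We also use that, conditionally on the past at a stopping time, an admissible process continues as an admissible process; see~\cite[Sections~1.2 and~6.1]{SV}. Lower bounds for successive hitting probabilities can therefore be multiplied.

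\begin{lemma}\label{steer}
For $J\ge1$ there is $R_J\ge1$, and for $\eta\in(0,1]$ there is $c=c(J,\eta)>0$, such that the following holds. If $|x|,|y|\le J$ and $\frac12\le T\le J$, then every admissible process started at $(0,x)$ satisfies
\[
\pr\Big(|X_T-y|<\eta,\ \sup_{t\le T}|X_t|<R_J\Big)\ge c .
\]
\end{lemma}
\begin{proof}
Let $\varphi_0=0$ and $\dot\varphi_t=B^*\e^{-tA^*}\Gamma_T^{-1}(\e^{-TA}y-x)$. Replacing $M$ by $\varphi$ in the equation for $X$ gives the path
\[
\phi_t=\e^{tA}x+\e^{tA}\Gamma_t\Gamma_T^{-1}(\e^{-TA}y-x),
\]
which is the mean of the Gaussian bridge in~\cite{habermann}. It ends at $y$, and $\phi$ and $\dot\varphi$ are bounded in terms of $J$. With $N=M-\varphi$, we have
\[
X_t-\phi_t=BN_t+\int_0^tA\e^{(t-s)A}BN_s\dd s .
\]
So it suffices to bound $\pr(\sup_{t\le T}|N_t|<\beta)$ from below, for a fixed $\beta>0$. Put $g=\beta^2-|N|^2$. While $g>0$, It\^o's formula shows that the drift of $g^2$ is at least
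\[
4\lambda|N|^2-Cg=4\lambda\beta^2-(C+4\lambda)g\ge-C'g^2 .
\]
Hence $\e^{C't}g^2$, stopped when $g$ vanishes, is a submartingale. As $g^2\le\beta^4$ with equality at time $0$, the probability in question is at least $\e^{-C'T}$.
\end{proof}

\begin{lemma}\label{dense}
There is $\delta\in(0,1)$ such that for each $J\ge1$ there is $c>0$ with the following property. If $G$ is open and $|\cc\setminus G|\le\delta|\cc|$, then some compact subset of $G$ is hit with probability at least $c$, before leaving $[-J,1]\times\ball_{R_J}$, by every admissible process started in $[-J,-1]\times\overline\ball_J$.
\end{lemma}
\begin{proof}
Take a compact $F\subset G\cap\cc$ with $|\cc\setminus F|\le2\delta|\cc|$. By Doob's inequality, there is $t_0\in(0,1)$ such that an admissible process started in $\{0\}\times\ball_{1/2}$ stays in $\ball_1$ up to time $t_0$ with probability at least $\frac12$. If it does so and avoids $F$, it spends time $t_0$ in $\cc\setminus F$. By Theorem~\ref{krylovthm}, this has probability at most $C\delta^{1/p}/t_0$, which is at most $\frac14$ for small $\delta$. Such a process therefore hits $F$ within $\cc$ with probability at least $\frac14$. To reach $\{0\}\times\ball_{1/2}$, apply Lemma~\ref{steer}.
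\end{proof}

Set $\ct=(3,6)\times\ball_2$ and $R=\max(4,R_6)$.

\begin{propn}\label{hitting}
There are $c,\chi>0$ such that, for every open $E\subset\ct$, every admissible process started in $\cd^-$ visits $E$ before leaving $\cd$ with probability at least $c|E|^\chi$.
\end{propn}
\begin{proof}
Assume that $E$ is not empty. Call a point \emph{$\pi$-good} if every admissible process started there visits $E$ before leaving $\cd$ with probability at least $\pi$. Let $\ct'=(2,6)\times\ball_3$, and let $\nu$ be the measure $\e^{-t\tr A}\dd t\dd x$, which is invariant under $\Psi$.

\emph{Step 1: enlarging a set.} Let $G\subset\ct'$ be open and non-empty, let $r\le1$, and suppose that
\begin{equation}\label{sparse}
|\cc_r(z)\setminus G|>\delta|\cc_r(z)|\qquad\text{for all }z\in G .
\end{equation}
Small cylinders around $z\in G$ lie in $G$. By continuity, there is thus $r_z<r$ with $|\cc_{r_z}(z)\setminus G|=\delta|\cc_{r_z}(z)|$. Let $W\supset G$ be the union of these cylinders. By~\eqref{engulf} and Vitali's covering lemma, a disjoint subfamily has total volume at least $L^{-Q-2}|G|$. So $|W\setminus G|\ge\delta L^{-Q-2}|G|$, and hence
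\[
\nu(W)\ge(1+2c_0)\nu(G)
\]
for a constant $c_0>0$. Fix $J>2$ with $(1-2/J)(1+2c_0)\ge1+c_0$, and define the open set
\[
G'=\bigcup_{z\in G}\big\{\Psi_{-h}(\zeta)\colon\zeta\in\cc_{r_z}(z),\ 2r_z^2<h<Jr_z^2\big\}.
\]
Consider one flow line, parametrised by time. For each of its points $t$ in $W$, there is $k>0$ such that $(t-Jk,t-2k)$ lies in a component $(t_1,t_2)$ of the trace of $G'$ on this line. Then $(J-2)k\le t_2-t_1$, and so
\[
t_1<t\le t_2+\frac{2(t_2-t_1)}{J-2}.
\]
Summing over components and integrating over flow lines gives
\begin{equation}\label{growth}
\nu(G')\ge(1-2/J)\,\nu(W)\ge(1+c_0)\,\nu(G).
\end{equation}

In the coordinates $\Theta_{z,r_z}$, the part of $G'$ produced by $z$ lies in $[-J',-1]\times\overline\ball_{J'}$ for a constant $J'\ge1$. There is $C_1$ such that, for all $z\in\ct'$ and $r\le1$, the set $\Theta_{z,r}([-J',1]\times\ball_{R_{J'}})$, enlarged to include $\Theta_{z,r}([-J',-1]\times\overline\ball_{J'})$, lies within distance $C_1r$ of $z$. Fix $r_*\le\frac12$ with $2C_1r_*<1$. For $r\le r_*$, these sets lie in $\cd$. Lemma~\ref{dense} then gives a constant $c_1\in(0,1)$ such that, if all points of $G$ are $\pi$-good, all points of $G'$ are $c_1\pi$-good. Each point of $G'$ is within distance $C_1r$ of a point of $G$ with a later time coordinate.

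\emph{Step 2: iteration.} Put $G_0=E$ and $r_k=2^{-k}r_*$. As long as~\eqref{sparse} holds for $G_k$ and $r_k$, let $G_{k+1}=G_k'$. The total displacement is less than $1$, so all these sets lie in $\ct'$. The points of $G_k$ are $c_1^k$-good. By~\eqref{growth}, the construction stops at some $k$ with $(1+c_0)^k\le C/|E|$. There is then $z\in G_k$ with $|\cc_{r_k}(z)\setminus G_k|\le\delta|\cc_{r_k}(z)|$.

\emph{Step 3: reaching the last cylinder.} Let $Z_j=\Theta_{z,r_j}(\{-1\}\times\overline\ball_1)$. By Lemma~\ref{steer} with $J=6$ and $\eta=r_*^{2n-1}$, a process started in $\cd^-$ reaches $Z_0$ within $\cd$ with probability bounded below by a constant. In the coordinates $\Theta_{z,r_j}$, passing from $Z_j$ to $Z_{j+1}$ means passing from $\{-1\}\times\overline\ball_1$ to $\{-\frac14\}\times D_{1/2}\overline\ball_1$. By Lemma~\ref{steer}, this happens within $\cd$ with probability at least a constant $c_2\in(0,1)$. From $Z_k$, Lemma~\ref{dense} leads to $G_k$. Hence all points of $\cd^-$ are $c(c_1c_2)^k$-good, and the bound on $k$ proves the proposition.
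\end{proof}

This yields the weak Harnack inequality. Put $\varepsilon=1/\chi$.

\begin{lemma}\label{weak}
Let $u$ be $C^2$ near $\cd$, and suppose that $u\ge0$ and $\lo u\le f$ on $\cd$. Then, for all $\ell>0$,
\[
|\{u>\ell\}\cap\ct|\le C\,\ell^{-\varepsilon}\Big(\inf_{\cd^-}u+\|f\|_{L^p(\cd)}\Big)^{\varepsilon}.
\]
\end{lemma}
\begin{proof}
Let $\eta>0$. At each point of $\cd$, choose a matrix in $\cs$ which minimises $a\mapsto\tr(BaB^*\nabla^2u)$. By continuity of $\nabla^2u$, this matrix is within $\eta$ of being optimal on a neighbourhood. A partition of unity then gives a smooth $\cs$-valued coefficient, constant outside a compact set, whose operator $\lo^\eta$ satisfies $\lo^\eta u\le f+\eta$ on $\cd$.

The associated stochastic differential equation has Lipschitz coefficients, and its solution started at $z_0\in\cd^-$ is admissible. Stop it on entering $E=\{u>\ell\}\cap\ct$ or on leaving $\cd$. It\^o's formula, Proposition~\ref{hitting} and Theorem~\ref{krylovthm} give
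\[
c\,\ell\,|E|^\chi\le u(z_0)+C\|f\|_{L^p(\cd)}+7\eta .
\]
Let $\eta\to0$ and take the infimum over $z_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{harnack}]
Let $\omega=\osc_\cd u$, which we may assume to be positive. One of the functions $u-\inf_\cd u$ and $\sup_\cd u-u$ exceeds $\omega/3$ on at least half of $\ct$. Applying Lemma~\ref{weak} to it gives
\[
\osc_{\cd^-}u\le(1-c)\osc_\cd u+\|f\|_{L^p(\cd)}
\]
with $c\in(0,1)$. Choose $\bar r\in(0,1)$ such that $\Theta_{0,\bar r}(\cd)\subset\cd^-$ and $\Theta_{z,\bar r}(\cd)\subset\cd$ for all $z\in\cd^-$. We apply the last inequality in the coordinates $\Theta_{z,\bar r^j}$ for $j\ge1$, in which the right-hand side has norm at most $\bar r^j\|f\|_{L^p(\cd)}$. By iteration, there is $\alpha'>0$ with
\[
\osc_{\Theta_{z,r}(\cd)}u\le Cr^{\alpha'}\Big(\sup_\cd|u|+\|f\|_{L^p(\cd)}\Big)\qquad(z\in\cd^-,\ r\le\bar r).
\]
If $z,z'\in\cd^-$ are close and $z'$ is not earlier than $z$, then $z'\in\Theta_{z,r}(\cd)$ for some $r\le C|z-z'|^{1/(2n)}$. This proves~\eqref{holder}.

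For~\eqref{harnackineq}, it suffices by homogeneity to bound $u$ on $\cd^+$ when $u\ge0$ and $\inf_{\cd^-}u+\|f\|_{L^p(\cd)}\le1$. In this case Lemma~\ref{weak} gives
\begin{equation}\label{tail}
|\{u>\ell\}\cap\ct|\le C\ell^{-\varepsilon}.
\end{equation}
We claim that there are positive constants $\beta$, $L_1$ and $\ell_0$ with the following property. If $z$ is within distance $\frac12$ of $\cd^+$ and $u(z)=\ell\ge\ell_0$, then $u>(1+\beta)\ell$ somewhere in $\Theta_{z,r}(\cd)$, where $r=L_1\ell^{-\varepsilon/(Q+2)}$.

We choose $\ell_0$ last, and so large that $r\le1$ and $\Theta_{z,r}(\cd)\subset\ct$. If the claim fails, then $v=(1+\beta)\ell-u\circ\Theta_{z,r}$ is non-negative on $\cd$, and $v(0,0)=\beta\ell$. Lemma~\ref{weak} shows that
\[
|\{v>\ell/2\}\cap\ct|\le C(\beta+1/\ell)^\varepsilon\le|\ct|/2
\]
if $\beta$ is small and $\ell_0$ is large. Then $u>\ell/2$ on a subset of $\ct$ of volume at least $r^{Q+2}|\ct|/2=L_1^{Q+2}\ell^{-\varepsilon}|\ct|/2$. For large $L_1$ this contradicts~\eqref{tail}, and the claim follows.

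Suppose that $u\ge\ell_0$ at a point of $\cd^+$. Applying the claim repeatedly gives points $z_j$ with $u(z_j)\ge(1+\beta)^j\ell_0$ and $|z_{j+1}-z_j|\le Cu(z_j)^{-\varepsilon/(Q+2)}$. If $\ell_0$ is large enough, these distances sum to less than $\frac12$, so the construction never stops. This is impossible because $u$ is bounded on $\cd$. Hence $u<\ell_0$ on $\cd^+$.
\end{proof}

\section{Stationary analysis for Stein kernels}\label{sec:stein}
A Stein kernel need not be bounded, symmetric or positive. We therefore run the argument only while its conditional mean stays close to the identity.

Let $N$ be a standard Gaussian vector independent of $(X,\tau)$. For $s>0$, let $f_s$ be the density of $X^s=\e^{-s}X+\sqrt{1-\e^{-2s}}\,N$ with respect to $\gamma$, and set
\[
b_s(x)=\E[\tau-I\mid X^s=x],\qquad w_s=\nabla\log f_s .
\]
By Mehler's formula, $f_s>0$ and $f_sb_s$ are smooth, and both evolve under the Ornstein--Uhlenbeck semigroup with generator $\Delta-\langle x,\nabla\rangle$. Write $\|\cdot\|_s$ for the norm in $L^2(f_s\gamma)$. Jensen's inequality gives $\|b_s\|_s\le S$. Since $w_s(x)=x-(1-\e^{-2s})^{-1/2}\,\E[N\mid X^s=x]$, the norm $\|w_s\|_s$ is locally bounded on $(0,\infty)$.

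For a matrix field $U$, set $(\delta U)_j=\sum_i(x_iU_{ji}-\pt_iU_{ji})$. We use the standard bound for the Gaussian divergence~\cite[Proposition~1.3.1]{nualart}: if $U\in W^{1,2}(\gamma)$, then
\begin{equation}\label{divergence}
\|\delta U\|_{L^2(\gamma)}^2\le\|U\|_{L^2(\gamma)}^2+\|\nabla U\|_{L^2(\gamma)}^2 .
\end{equation}

\begin{lemma}\label{local}
With $\eta_s=(1-2|b_s|)_+$, we have
\[
\|\eta_sw_s\|_s\le\e^{-2s}\big(2S+4\|\nabla b_s\|_s\big).
\]
\end{lemma}
\begin{proof}
We drop the index $s$ and assume that $\|\nabla b\|$ is finite. Applying~\eqref{steinid} to $X$ and Gaussian integration by parts to $N$ gives
\[
\E[X^s_j\varphi(X^s)]-\E[\pt_j\varphi(X^s)]=\e^{-2s}\sum_i\E[b_{ji}(X^s)\,\pt_i\varphi(X^s)].
\]
This says that $\delta(fb)=\e^{2s}fw$. For $U=\eta\sqrt f\,b$, the product rule then yields
\begin{align*}
\delta U&=\sqrt f\,\big(\e^{2s}\eta w+\tfrac12\eta\,bw-b\nabla\eta\big),\\
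\nabla U&=\sqrt f\,\big(\eta\nabla b+b\otimes\nabla\eta+\tfrac12\eta\,b\otimes w\big).
\end{align*}
Almost everywhere on $\{|b|\ge\frac12\}$, both $\eta$ and $\nabla\eta$ vanish. On $\{|b|<\frac12\}$, we have $|\nabla\eta|\le2|\nabla b|$ and $\eta+2|b|=1$. Hence $U\in W^{1,2}(\gamma)$, and
\[
\|\nabla U\|_{L^2(\gamma)}\le\|\nabla b\|+\tfrac14\|\eta w\|,\qquad
\e^{2s}\|\eta w\|\le\|\delta U\|_{L^2(\gamma)}+\|\nabla b\|+\tfrac14\|\eta w\| .
\]
Combining these with~\eqref{divergence} and $\|U\|_{L^2(\gamma)}\le S$ gives
\[
\big(\e^{2s}-\tfrac12\big)\|\eta w\|\le S+2\|\nabla b\| .
\]
It remains to note that $\e^{2s}-\frac12\ge\frac12\e^{2s}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stein}]
We may assume that $S\le\frac18$. Fix $0<s_0<s_1$ and put $T=s_1-s_0$. Under a measure $\mathbb Q$, let $(Y_t)_{t\le T}$ be a stationary solution of $\mathrm dY=-Y\dd t+\sqrt2\dd W$. Then $L_t=f_{s_1-t}(Y_t)$ and $(f_{s_1-t}b_{s_1-t})(Y_t)$ are $\mathbb Q$-martingales.

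Under $\pr'=L_T\mathbb Q$, the variable $Y_t$ has law $f_{s_1-t}\gamma$. The process $b_{s_1-t}(Y_t)$ is a $\pr'$-martingale whose second moment is at most $S^2$. Its quadratic variation, summed over the entries, grows at rate $2|\nabla b_{s_1-t}(Y_t)|^2$. So
\[
\int_{s_0}^{s_1}\|\nabla b_s\|_s^2\dd s\le\frac{S^2}2 .
\]
By Lemma~\ref{local} and Minkowski's inequality,
\begin{equation}\label{fisher}
\Big(\int_{s_0}^{s_1}\|\eta_sw_s\|_s^2\dd s\Big)^{1/2}\le(1+2\sqrt2)S .
\end{equation}

Let $\sigma$ be the first time at which $|b_{s_1-t}(Y_t)|\ge\frac14$, with $\sigma=T$ if there is none. Doob's inequality gives $\pr'(\sigma<T)\le16S^2$. Before $\sigma$ we have $\eta_{s_1-t}(Y_t)\ge\frac12$. Under $\pr'$, the drift of $\log L_t$ is $|w_{s_1-t}(Y_t)|^2$. With $h(s)=\int f_s\log f_s\dd\gamma$, we deduce from~\eqref{fisher} that
\[
\E_{\mathbb Q}[L_\sigma\log L_\sigma]
=h(s_1)+\E_{\pr'}\int_0^\sigma|w_{s_1-t}(Y_t)|^2\dd t\le h(s_1)+60S^2 .
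\]
Moreover,
\[
\E_{\mathbb Q}|L_T-L_\sigma|\le\E_{\mathbb Q}\big[(L_T+L_\sigma)\mathbf 1_{\{\sigma<T\}}\big]=2\,\pr'(\sigma<T).
\]
Pinsker's inequality, applied to $L_\sigma$, now gives
\[
d_{\rm TV}(X^{s_0},\gamma)=\tfrac12\E_{\mathbb Q}|L_T-1|\le16S^2+\sqrt{h(s_1)/2+30S^2}.
\]
By convexity, $h(s_1)$ is at most the mean relative entropy, with respect to $\gamma$, of the Gaussian law of $X^{s_1}$ given $X$. This tends to zero as $s_1\to\infty$, because $\E|X|^2<\infty$. Finally, let $s_0\to0$ and use the lower semicontinuity of total variation under weak convergence. We obtain $d_{\rm TV}(X,\gamma)\le(2+\sqrt{30})S\le8S$.
\end{proof}

\section{Illustrative examples}\label{sec:ex}
\subsection{Kinetic Fokker--Planck equation}
For $(v,y)\in\R^m\times\R^m$, consider
\[
\lo=\pt_t+\langle v,\nabla_y\rangle+\tfrac12\tr\big(a(t,v,y)\nabla_v^2\big).
\]
Changing the signs of $t$ and $y$ turns $\lo u=0$ into the usual forward equation. Here $A_r=A$ and $Q=4m$. In $m\times m$ blocks,
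\[
\Sigma_s=\begin{pmatrix}s/2&-s^2/6\\-s^2/6&s^3/12\end{pmatrix},\qquad
\Sigma_s'=\begin{pmatrix}1/2&-s/3\\-s/3&s^2/4\end{pmatrix}.
\]
The constant $\kappa$ is the upper left entry of $(\Sigma_s')^{-1}$, which is $18$. Theorems~\ref{krylovthm} and~\ref{harnack} thus hold with $p_0=4m+2+144m^2(\Lambda/\lambda)^2$.

The negative correlation in $\Sigma_s$ is essential to the proof. With a diagonal covariance, the drift would contribute only a mixed derivative $\pt_v\pt_y$ to~\eqref{FP}, and there would be no diffusion in $y$.

\subsection{Martingales with iterated time integrals}
Let $m=1$, and let $X$ consist of a martingale with $\lambda\le\mathrm d\langle M\rangle_t/\mathrm dt\le\Lambda$ and its first $d-1$ iterated time integrals. Then $Q=d^2$, and $\kappa$ is the best constant in
\[
P(0)^2\le\kappa\int_0^1tP(t)^2\dd t
\]
over polynomials $P$ of degree less than $d$. The Jacobi polynomial of degree $k$ that is orthonormal for the weight $t$ on $[0,1]$ has squared value $2(k+1)^3$ at $0$. Summing over $k<d$ gives $\kappa=d^2(d+1)^2/2$. By Theorem~\ref{krylovthm}, the vector $X_t$ has a density in $\R^d$ for almost every $t$, however the volatility depends on the past.

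\subsection{Normal approximation}
Let $F$ be a random vector in $\R^d$ with identity covariance, each of whose components lies in a Wiener chaos of positive order. By the proof of~\cite[Theorem~4.3]{NR}, it has a Stein kernel with $S^2\le\E|F|^4-d(d+2)$. Theorem~\ref{stein} gives
\[
d_{\rm TV}(F,\gamma)\le8\sqrt{\E|F|^4-d(d+2)} .
\]
In contrast to~\cite{NPS}, there is no logarithmic factor, and the constant depends neither on $d$ nor on the orders of the chaoses.

Next, let $\xi_1,\xi_2,\dots$ be independent with a common centred law which has identity covariance and Poincar\'e constant $C_P$. By~\cite{CFP}, the sum $k^{-1/2}(\xi_1+\dots+\xi_k)$ has a Stein kernel with $S^2\le d(C_P-1)/k$. Its total variation distance to $\gamma$ is therefore at most $8\sqrt{d(C_P-1)/k}$.

Finally, for $d\ge2$, the uniform law on the sphere of radius $\sqrt d$ has the Stein kernel $(dI-XX^*)/(d-1)$, with $S^2=d/(d-1)$. This law is singular with respect to $\gamma$. So the constant $8$ in Theorem~\ref{stein} cannot be replaced by a number smaller than $1$.

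\end{document}
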